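\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]

\def\R{{\mathbb R}}
\def\Rn{{{\mathbb R}^n}}
\def\Z{{\mathbb Z}}
\def\p#1{{\left({#1}\right)}}
\def\n#1{{\left\|{#1}\right\|}}
\def\jp#1{{\left\langle{#1}\right\rangle}}
\def\id{\operatorname{id}}

\title[Weighted trace theorems]{Weighted trace theorems: the sharp loss in the
Mizohata--Takeuchi estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the sharp power loss in the Mizohata--Takeuchi trace estimate for
several classes of hypersurfaces of finite smoothness in $\Rn$. For closed
hypersurfaces with non-vanishing Gaussian curvature, the exponent $(n-1)/(n+1)$,
previously known to be sharp in the class $C^2$, is sharp in the class $C^n$.
Without curvature assumptions, the sharp exponent in the class $C^s$ is
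$\min\{1,(n-1)/s\}$ for $1\le s\le\max\{3,n-1\}$. We also compute the exponent
of a generic closed $C^2$ hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\Rn$, $n\ge2$, be a closed hypersurface with surface measure
$d\omega$. The classical trace theorem is the estimate
\begin{equation}\label{trace}
\n{(w(D)^{1/2}f)_{|\Sigma}}^2_{L^2(\Sigma;d\omega)}\le C\n{f}^2_{L^2(\Rn)}
\end{equation}
for the weight $w(x)=\jp{x}^{-2\sigma}$. It holds exactly when $\sigma>1/2$,
that is, when $w$ is integrable along lines. Ruzhansky and Sugimoto \cite{RS}
found substitutes for it in the critical case $\sigma=1/2$ when the Gaussian
curvature does not vanish, and gave the best constant when $\Sigma$ is a sphere
and $w$ is radial. For an arbitrary weight, the Mizohata--Takeuchi conjecture
predicted that the best constant is controlled by
\[
\n{w}_X=\sup_{L}\int_L w,
\]
where $L$ runs over the lines in $\Rn$. This is now known to fail, by a power of
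the diameter of the support of $w$ (see \cite{Ca,CZ,CFKOZZ}). Our aim is to find
that power in terms of the smoothness and the curvature of $\Sigma$.

The lower bounds all come from one construction. Earlier power losses for
hypersurfaces of finite smoothness were obtained by bending a hypersurface
through the nearby points of a random lattice. We start instead from a
hypersurface which already contains many lattice points, and deform the lattice
and the hypersurface together, one digit at a time. This costs far less
smoothness.

We now fix the notation. A hypersurface is either closed (compact, connected and
without boundary) or a graph over a closed cube. For non-integer $s$, the class
$C^s$ is the H\"older class. A weight is a bounded non-negative Borel function.
Let $C_\Sigma(R)$ be the best constant in
\begin{equation}\label{MT}
\n{(w(D)^{1/2}f)_{|\Sigma}}^2_{L^2(\Sigma;d\omega)}
\le C_\Sigma(R)\n{w}_X\n{f}^2_{L^2(\Rn)}
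\end{equation}
for weights supported in $\{|x|\le R\}$, and put
\[
\alpha(\Sigma)=\limsup_{R\to\infty}\frac{\log C_\Sigma(R)}{\log R}.
\]
In another common form of the problem only lines parallel to some normal of
$\Sigma$ enter $\n{w}_X$. We then write $C^\perp_\Sigma(R)$ and
$\alpha^\perp(\Sigma)$. Clearly $\alpha\le\alpha^\perp$, with equality for
closed hypersurfaces.

The trace theorem of Agmon and H\"ormander \cite{AH} gives $\alpha(\Sigma)\le1$.
Carbery, Iliopoulou and Wang \cite{CIW} proved that
\begin{equation}\label{CIW}
\alpha(\Sigma)\le\frac{n-1}{n+1}
\end{equation}
for convex $C^2$ hypersurfaces with non-vanishing Gaussian curvature. Cairo and
Zhang \cite{CZ} constructed $C^k$ hypersurfaces with
\begin{equation}\label{CZ}
\alpha(\Sigma)\ge\frac{n-1}{n-1+k},
\end{equation}
which matches \eqref{CIW} only for $k=2$. Our first result says that
\eqref{CIW} cannot be improved even when $\Sigma$ has $n$ derivatives.

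\begin{thm}\label{Th:curved}
Let $n\ge2$. There is a closed hypersurface $\Sigma\subset\Rn$ of class $C^n$,
with non-vanishing Gaussian curvature, such that
\[
\alpha(\Sigma)=\frac{n-1}{n+1}.
\]
Moreover, for every $s\ge2$ there are graphs $\Sigma_1$ and $\Sigma_2$,
arbitrarily close in $C^s$ to the paraboloid over the unit cube, such that
\begin{equation}\label{curved}
\alpha(\Sigma_1)\ge\frac{n-1}{\max\{n+1,s+1\}},\qquad
\alpha^\perp(\Sigma_2)\ge\frac{n-1}{\max\{n+1,s\}}.
\end{equation}
These are equalities for $s\le n$ and for $s\le n+1$, respectively.
\end{thm}

For $k>2$, the first bound in \eqref{curved} improves \eqref{CZ} in all
dimensions $n\ge3$. The second shows that already in the plane the exponent
$1/3$ is sharp for convex $C^3$ arcs if only normal lines are used.

The conjecture was formulated without any assumption on the curvature. In this
generality the loss is larger.

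\begin{thm}\label{Th:general}
Let $n\ge2$ and $1\le s\le\max\{3,n-1\}$. Then every $C^s$ hypersurface
$\Sigma\subset\Rn$ satisfies
\begin{equation}\label{general}
\alpha(\Sigma)\le\alpha^\perp(\Sigma)\le\min\Big\{1,\frac{n-1}{s}\Big\},
\end{equation}
and there is a closed $C^s$ hypersurface for which equality holds. For all
larger $s$ there is still a closed $C^s$ hypersurface with
$\alpha(\Sigma)\ge(n-1)/s$.
\end{thm}

Thus in the class $C^{n-1}$, and in particular for $C^2$ surfaces in $\R^3$, the
Agmon--H\"ormander bound admits no power improvement at all. For any fixed
$k\ge2$, Theorems \ref{Th:curved} and \ref{Th:general} give the sharp exponent
for closed $C^k$ hypersurfaces in every dimension $n>k$. It is $(n-1)/(n+1)$
under the curvature condition, and $1$ without it.

In the class $C^2$ we can say which hypersurfaces produce which loss. For
$\xi\in\Sigma$ let $v(\xi)$ be the largest dimension of a tangent subspace on
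which the second fundamental form vanishes identically. Equivalently,
$v(\xi)=n-1-\max\{k_+,k_-\}$, where $k_\pm$ count the positive and the negative
principal curvatures. Put
\[
v(\Sigma)=\min\Big\{2,\ \max_{\xi\in\Sigma}v(\xi)\Big\}.
\]

\begin{thm}\label{Th:generic}
Every $C^2$ hypersurface $\Sigma\subset\Rn$ satisfies
\begin{equation}\label{generic}
\alpha(\Sigma)\le\alpha^\perp(\Sigma)\le\frac{n-1}{n+1-v(\Sigma)}.
\end{equation}
Equality holds for a residual set of $C^2$ embeddings into $\Rn$ of any given
closed $(n-1)$-dimensional manifold.
\end{thm}

So the exponent of a generic closed $C^2$ hypersurface is one of the numbers
$(n-1)/(n+1)$, $(n-1)/n$ and $1$, and the first occurs exactly when the Gaussian
curvature has no zeros. For example, a generic non-convex closed $C^2$ curve has
exponent $1/2$. The case $v(\Sigma)=0$ is contained in \cite{CIW,CZ,Fe}; the
other two cases are the new ones.

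All the lower bounds above are consequences of the following more general
result, which turns lattice points on a hypersurface into a loss in \eqref{MT}.

\begin{thm}\label{Th:lattice}
Let $\Sigma\subset\Rn$ be a $C^1$ hypersurface, let $t_1,\dots,t_n\ge0$ and
$t\ge1$ be integers, and let $\kappa>0$. Suppose that there are infinitely many
balls $B$, whose doubles are pairwise disjoint and avoid the boundary of
$\Sigma$, with the following property. For some $c_B>0$ and all large integers
$N$, the set $\Sigma\cap B$ contains at least $c_BN^\kappa$ points of the lattice
\[
\Lambda_N=N^{-t_1}\Z\times\dots\times N^{-t_n}\Z
\]
at mutual distances at least $N^{-t}$. Let $s\ge1$ and
\begin{equation}\label{tau}
\tau=\max\Big\{\sum_{i=1}^nt_i,\ \ st+\sum_{i=1}^n(t_i-t)_+\Big\}.
\end{equation}
Then there is a diffeomorphism $\Phi$ of $\Rn$, equal to the identity outside
the doubled balls and arbitrarily close to it in $C^s$, such that
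\[
\alpha(\Phi(\Sigma))\ge\kappa/\tau.
\]
If the last component of the normal of $\Sigma$ never vanishes, the same
statement holds for $\alpha^\perp$ with the term $(t_n-t)_+$ omitted from
\eqref{tau}.
\end{thm}

For instance, a quadric containing an open piece of a $2$-plane has small $C^2$
perturbations with $\alpha=1$. Hence for $n\ge5$ non-vanishing Gaussian
curvature, without convexity, does not reduce the exponent of a $C^2$ graph.

We do not determine the exponents of the sphere and the paraboloid themselves,
and we do not claim that the ranges of $s$ in Theorems \ref{Th:curved} and
\ref{Th:general} are the largest possible. The next section recalls the earlier
work on which we rely and contains the proofs.

\section{Extension estimates and trace theorems}
\label{S2}

By duality and Plancherel's theorem, \eqref{MT} is equivalent to
\begin{equation}\label{ext}
\int_{\Rn}|\widehat{g\,d\omega}(x)|^2w(x)\,dx
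\le(2\pi)^nC_\Sigma(R)\n{w}_X\n{g}^2_{L^2(\Sigma;d\omega)}.
\end{equation}
In particular $\alpha$ is invariant under invertible affine maps. Estimates of
this kind on the level sets of a symbol are equivalent to smoothing estimates
for the corresponding evolution equation; see \cite{RS}. The conjecture that
$C_\Sigma(R)$ is bounded grew out of work of Takeuchi and Mizohata on
Schr\"odinger equations with first order terms \cite{Mi}. For the sphere and
radial weights it was proved by Barcel\'o, Ruiz and Vega \cite{BRV} and by
Carbery and Soria \cite{CS}.

Cairo \cite{Ca} disproved the conjecture by a logarithmic factor, using positive
definite weights. Cairo and Zhang \cite{CZ} obtained \eqref{CZ} with such
weights built from random projections of lattices of high rank, and Fenves
\cite{Fe} showed that a power loss is generic in $C^k$. Cairo, Fenves,
Kova\v{c}, Oliveira, Zakharov and Zhang \cite{CFKOZZ} used number fields to
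prove a loss by a small positive power for every non-flat hypersurface of class
$C^s$, $s>2$, including the sphere. In the other direction, Kim and Wang
\cite{KW} proved the bound $R^{1/2+\varepsilon}$ for the hyperbolic paraboloid
in $\R^3$.

We take the positive definite weights from \cite{Ca}, and the use of a
progression of large rank in general position from \cite{CZ}. The lattice points
on the paraboloid give a well known family of special solutions of the
Schr\"odinger equation \cite{BBCRV}. As is explained in \cite{CZ}, a lattice of
rank $n$ yields no loss by itself, because too many of its points lie in one
hyperplane. Our observation is that the expansion in base $M$ presents a box in
such a lattice as a progression of large rank whose generators live at different
scales. A generator of length $\ell$ can be moved by almost $\ell^s$,
independently of the others, by a diffeomorphism which is close to the identity
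in $C^s$. This keeps the additive structure and destroys the rich hyperplanes.

Throughout, $\beta\ge0$ is a fixed Schwartz function on $\R$ with $\beta\ge1$ on
$[-1,1]$ and with $\widehat\beta$ supported in $[-1,1]$.

\begin{proof}[Proof of Theorem \ref{Th:lattice}]
We first work in one of the balls $B$. Fix $0<\eta<1$, then an integer
$k\ge2n(\tau+1)/\eta$, and then an integer $T$ such that
\[
T\eta\ge\max\{k,\,2(n+s+3)\}.
\]
For a large integer $M$ put
\[
N=M^T,\qquad R=N^{\tau+\eta}.
\]
Constants may depend on everything except $M$. Consider the pairs $j=(i,l)$ with
$1\le i\le n$ and $1\le l\le Tt_i$. There are $J=T\sum t_i$ of them, and we
identify them with $1,\dots,J$ in such a way that $l$ is non-decreasing.

\smallskip
\emph{Digits.}
Choose $\zeta_0$ uniformly at random in $\Lambda_N\cap[0,1)^n$. For each
$\zeta\in\Lambda_N$, the $J$ digits in base $M$ of the fractional parts of the
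coordinates of $\zeta-\zeta_0$ are independent and uniformly distributed. The
probability that none of them equals $M-1$ is $(1-1/M)^J\ge1/2$. For
$\zeta\in B$ the integer parts take boundedly many values. Hence there are
$\zeta_1\in\Rn$ and an $N^{-t}$-separated set $P\subset\Sigma\cap B$ with
$\#P\ge cN^\kappa$ such that
\begin{equation}\label{digits}
\zeta=\zeta_1+\sum_{j=(i,l)}a_j(\zeta)M^{-l}\mathbf e_i,
\qquad a_j(\zeta)\in\{0,\dots,M-2\},
\end{equation}
for all $\zeta\in P$. Here $\mathbf e_1,\dots,\mathbf e_n$ is the standard basis.

We claim that for each $j=(i,l)$ there is $F_j\in C^\infty(\Rn)$ with
\begin{equation}\label{Fj}
F_j=a_j\ \text{ on }P,\qquad \n{F_j}_{C^s}\le CM^{1+s+s\min\{l,Tt\}}.
\end{equation}
If $l>Tt$, we take the sum over $\zeta\in P$ of $a_j(\zeta)$ times a bump
function of radius $N^{-t}/3$ which equals $1$ at $\zeta$. If $l\le Tt$, let $H$
be a smooth $1$-periodic function such that
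\[
H=b\quad\text{on}\quad\Big[\frac bM,\frac{b+1}M-\frac1{M^2}\Big],
\qquad b=0,\dots,M-1,
\]
and $|H^{(q)}|\le C_qM^{1+2q}$ for all $q\ge0$. Put
$F_j(\xi)=H(M^{l-1}(\xi-\zeta_1)_i)$. Then $|\nabla^qF_j|\le C_qM^{1+q(l+1)}$,
which gives the bound in \eqref{Fj}. By \eqref{digits}, the fractional part of
$M^{l-1}(\zeta-\zeta_1)_i$ exceeds $a_j(\zeta)/M$ by a non-negative amount which
is at most
\[
(M-2)\sum_{q\ge2}M^{-q}\le\frac1M-\frac1{M^2}.
\]
So $F_j(\zeta)=a_j(\zeta)$, and the claim follows.

\smallskip
\emph{The deformation.}
Let $z_1,\dots,z_J\in[-1,1]^n$, to be chosen below, and put
\[
h_j=M^{-2-s-s\min\{l,Tt\}},\qquad
\gamma_j=M^{-l}\mathbf e_i+h_jz_j,\qquad
\gamma(b)=\sum_jb_j\gamma_j
\]
for $b\in\Z^J$. With a cut-off $\psi_B\in C_0^\infty(2B)$ equal to $1$ on $B$,
define $\Psi=\psi_B\sum_jh_jF_jz_j$. By \eqref{digits} and \eqref{Fj},
\begin{equation}\label{Psi}
\n{\Psi}_{C^s}\le C/M,\qquad
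\zeta+\Psi(\zeta)=\zeta_1+\gamma(a(\zeta))\quad(\zeta\in P).
\end{equation}

\smallskip
\emph{General position.}
Let $Z_j$ be the set of $b\in\Z^J$ with $|b|_\infty\le2M$ whose first non-zero
entry is $b_j$. For a unit vector $\theta$ put
\[
S(\theta)=\{j:\ |\gamma(b)\cdot\theta|\le2/R\ \text{ for some }b\in Z_j\}.
\]
We show that, for large $M$, the $z_j$ can be chosen so that
\begin{equation}\label{few}
\#S(\theta)<k\qquad\text{for every unit vector }\theta.
\end{equation}

Write $\lambda=\min\{l/T,t\}$ for $j=(i,l)$. The entries of $b\in Z_j$ whose
second index is less than $l$ vanish, so that
$\#Z_j\le CM^nN^{\sum_{i'}(t_{i'}-\lambda)_+}$. The convex function
$\lambda\mapsto s\lambda+\sum_{i'}(t_{i'}-\lambda)_+$ has maximum $\tau$ on
$[0,t]$. Therefore
\begin{equation}\label{count}
\#Z_j/h_j\le CM^{n+s+2}N^\tau .
\end{equation}
Take the $z_j$ independent and uniformly distributed in $[-1,1]^n$. For fixed
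$\theta$ let $\mathcal E_j$ be the event that $|\gamma(b)\cdot\theta|\le3/R$ for
some $b\in Z_j$. It depends only on $z_j,\dots,z_J$. If $b_j$ is a non-zero
integer, the random variable $b_jh_jz_j\cdot\theta$ has density at most $C/h_j$.
By \eqref{count}, the conditional probability of $\mathcal E_j$ given
$z_{j+1},\dots,z_J$ is at most
\[
\frac{C\,\#Z_j}{Rh_j}\le CM^{n+s+2}N^{-\eta}\le N^{-\eta/2}.
\]
Integrating in $z_1,z_2,\dots$ in this order, we see that any $k$ given events
$\mathcal E_j$ occur together with probability at most
$N^{-k\eta/2}\le R^{-n}$. So at least $k$ of the events occur with probability
at most $2^JR^{-n}$.

We apply this to all $\theta$ in a $c/R$-net of the unit sphere with
$O(R^{n-1})$ elements. For large $M$ we obtain $z_1,\dots,z_J$ for which fewer
than $k$ events occur at each point of the net. Since $|\gamma(b)|\le C$ for
$|b|_\infty\le2M$, this implies \eqref{few} if $c$ is small enough.

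\smallskip
\emph{The weight.}
Fix $\chi\in C_0^\infty(\Rn)$, supported in the unit ball, such that $\chi\ge0$,
$\widehat\chi\ge0$, and $\widehat\chi\ge1$ on the unit ball. A multiple of the
convolution square of an even bump function has these properties. With
$\mathcal A=\{0,\dots,2M\}^J$ put
\[
w(x)=M^{-J}\chi(x/R)\Big|\sum_{a\in\mathcal A}e^{ix\cdot\gamma(a)}\Big|^2.
\]
On a line $L=\{y+r\theta:r\in\R\}$ with $y\perp\theta$ we have
$\chi(x/R)\le C\beta(r/R)$. Expanding the square, we get
\[
\int_Lw\le CRM^{-J}\,
\#\{(a,a')\in\mathcal A^2:\ |\gamma(a-a')\cdot\theta|\le1/R\}.
\]
Fix $a'$. If two distinct values of $a$ are counted here, then the first
non-zero entry of their difference has its index in $S(\theta)$. So $a$ is
determined by its entries with indices in $S(\theta)$, and \eqref{few} gives
\begin{equation}\label{Xray}
\n{w}_X\le CRM^k\le CRN^\eta.
\end{equation}
On the other hand, each $b\in\Z^J$ with $|b|_\infty\le M$ is a difference of two
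elements of $\mathcal A$ in at least $M^J$ ways. Hence $\widehat w\ge0$, and
\begin{equation}\label{what}
\widehat w(\xi)\ge R^n\qquad\text{if }\ |\xi-\gamma(b)|\le1/R\
\text{ for some }|b|_\infty\le M.
\end{equation}

Let $\Phi$ be any diffeomorphism with $|\nabla\Phi-I|\le1/2$ which equals
$\id+\Psi$ on $2B$. For $\zeta\in P$ let $D_\zeta$ be the image under $\Phi$ of
$\{\xi\in\Sigma:|\xi-\zeta|\le1/(4R)\}$. These sets are disjoint because
$R\ge N^t$. Each has measure $\omega(D_\zeta)\ge cR^{1-n}$ and lies within
$1/(2R)$ of $\Phi(\zeta)$. Put
$g=\sum_{\zeta\in P}\omega(D_\zeta)^{-1}1_{D_\zeta}$. Then
$\n{g}_{L^2}^2\le CR^{n-1}\#P$, while \eqref{Psi} and \eqref{what} give
\[
\int|\widehat{g\,d\omega}|^2w\,dx
=\iint\widehat w(\xi-\xi')g(\xi)g(\xi')\,d\omega(\xi)\,d\omega(\xi')
\ge R^n(\#P)^2.
\]
Comparing with \eqref{ext} and \eqref{Xray}, we obtain for large $M$
\begin{equation}\label{onescale}
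C_{\Phi(\Sigma)}(R)\ge cN^{\kappa-\eta}\ge R^{(\kappa-2\eta)/(\tau+\eta)}.
\end{equation}

\smallskip
\emph{Conclusion.}
Enumerate a sequence of the balls as $B_2,B_3,\dots$, and let $\varepsilon>0$ be
small. In $B_q$ carry out the construction with $\eta=1/q$ and with $M$ so large
that $R\ge q$ and the resulting map $\Psi_q$ satisfies
$\n{\Psi_q}_{C^s}\le\varepsilon2^{-q}$. Then $\Phi=\id+\sum_q\Psi_q$ is a
$C^s$ diffeomorphism for which \eqref{onescale} holds for every $q$. Hence
$\alpha(\Phi(\Sigma))\ge\kappa/\tau$.

For the last assertion of the theorem, let $\tau$ now denote the modified
exponent. If $\varepsilon$ is small, all unit normals $\theta$ of $\Phi(\Sigma)$
satisfy $|\theta_n|\ge c_0$ with $c_0>0$ depending only on $\Sigma$. So
\eqref{few} is needed only for such $\theta$, and we choose the net among them.
The only step to be changed is the count \eqref{count}.

Since $h_j$ is non-increasing in $j$ and $h_j\ge1/R$, a vector $b\in Z_j$ can
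contribute to $\mathcal E_j$ only if it satisfies the non-random condition
\[
\Big|\sum_{(i',l')}b_{(i',l')}M^{-l'}\theta_{i'}\Big|\le CMh_j.
\]
Once the entries with $i'<n$ are fixed, this confines the number
$\sum_{l'}b_{(n,l')}M^{-l'}\in N^{-t_n}\Z$ to an interval of length $CMh_j$.
Each of its values arises from at most $5^J$ choices of the entries, because,
starting from the last one, each entry is determined modulo $M$. The number of
contributing vectors is therefore at most
\[
CM^nN^{\sum_{i'<n}(t_{i'}-\lambda)_+}\p{1+h_jN^{t_n}}.
\]
By the same convexity argument, this number divided by $h_j$ is at most
$CM^{n+s+2}N^\tau$. The rest of the proof is unchanged.
\end{proof}

For the upper bounds we pass to graphs. Let $Q_0=[0,1]^{n-1}$ and
$\phi\in C^1(Q_0)$. Write $x=(x',x_n)$, and for a cube $Q\subset Q_0$ put
\[
u_Q(x)=\int_Qe^{i(x'\cdot\xi+x_n\phi(\xi))}g(\xi)\,d\xi,\qquad
\n{w}_\phi=\sup_{y\in\R^{n-1},\,\xi\in Q_0}\int_\R w(y-r\nabla\phi(\xi),r)\,dr.
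\]
Let $C_\phi(R)$ be the best constant in
$\int|u_{Q_0}|^2w\le C_\phi(R)\n{w}_\phi\n{g}_{L^2}^2$ for weights supported in
the slab $|x_n|\le R$. The lines appearing here are normal to the graph. Since a
hypersurface is covered by finitely many similar copies of such graphs, an upper
bound for $\alpha^\perp$ follows from the corresponding bound for $C_\phi(R)$.

We record two elementary facts. First, for $Q=\xi_Q+\ell Q_0$ and $h>0$ let
\[
\phi_{Q,h}(\xi)=h^{-1}\p{\phi(\xi_Q+\ell\xi)-\phi(\xi_Q)
-\ell\xi\cdot\nabla\phi(\xi_Q)}.
\]
The change of variables
\begin{equation}\label{change}
x\mapsto\p{\ell(x'+x_n\nabla\phi(\xi_Q)),\ hx_n}
\end{equation}
shows that $\int|u_Q|^2w\le C_{\phi_{Q,h}}(hR)\n{w}_\phi\n{g}^2_{L^2(Q)}$. By
the Minkowski and Cauchy--Schwarz inequalities, for any partition of $Q_0$ into
cubes and any numbers $h_Q>0$ we thus have
\begin{equation}\label{subadd}
C_\phi(R)\le\sum_QC_{\phi_{Q,h_Q}}(h_QR).
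\end{equation}

Second, let $\rho(x)=(1+|x|)^{-10n}$ and $W=w*\rho$. A function $u$ whose
Fourier transform is supported in a set of bounded diameter satisfies
$|u|^2\le C|u|^2*\rho$. The integral of $w$ over any unit cube is at most
$C\n{w}_\phi$. Hence
\begin{equation}\label{W}
\int|u|^2w\le C\int|u|^2W,\qquad
W(x)\le\frac{C\n{w}_\phi}{(1+(|x_n|-R)_+)^{2}},\qquad
\n{W}_\phi\le C\n{w}_\phi.
\end{equation}
Together with Plancherel's theorem in $x'$ this gives the Agmon--H\"ormander
bound
\begin{equation}\label{AH}
C_\phi(R)\le C(1+R),
\end{equation}
where $C$ depends only on $n$ and on a bound for $\nabla\phi$.

We shall use the decoupling theorem of Bourgain and Demeter \cite{BD}. Let
$m\ge1$ and $p=2(m+2)/m$. Suppose that the Fourier transform of $F$ is supported
within $O(K^{-2})$ of a fixed bounded piece of the paraboloid in $\R^{m+1}$, and
let $F_\theta$ be the Fourier projections of $F$ to the sets $\theta\times\R$,
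where $\theta$ runs over a tiling of $\R^m$ by cubes of side $1/K$. Then
\begin{equation}\label{BD}
\n{F}_{L^p}^2\le C_\varepsilon K^\varepsilon\sum_\theta\n{F_\theta}_{L^p}^2
\qquad(\varepsilon>0).
\end{equation}

For $v=0$ the next theorem is due to \cite{CIW}, where it is derived from the
refined decoupling theorem of \cite{GIOW}; see also \cite{CLPY} for weighted
forms of the latter. We follow the same plan, and obtain the refinement that we
need from \eqref{BD} by an iteration in the manner of Pramanik and Seeger
\cite{PS}.

\begin{thm}\label{Th:upper}
Let $v\in\{0,1\}$ and $m=n-1-v\ge1$. Suppose that $\n{\phi}_{C^2}\le A$ and
that, at each point of $Q_0$, the matrix $\nabla^2\phi$ has $m$ eigenvalues of
one sign and of modulus at least $1/A$. Then
\[
C_\phi(R)\le CR^{\frac{n-1}{n+1-v}+\varepsilon}\qquad(R\ge1,\ \varepsilon>0),
\]
where $C$ depends only on $n$, $A$, $\varepsilon$ and a modulus of continuity of
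$\nabla^2\phi$.
\end{thm}

\begin{proof}
Put $p=2(m+2)/m$ and $r=(m+2)/2$, so that $2/p+1/r=1$. Let $K$ be a large
integer, and let $q$ be the quadratic Taylor form of $\phi$ at some point. We
first check that
\begin{equation}\label{dec}
\Big\|\sum_{Q'}F_{Q'}\Big\|_{L^p(\Rn)}^2\le D\sum_{Q'}\n{F_{Q'}}^2_{L^p(\Rn)},
\qquad D=C_{A,\varepsilon}K^{v/r+\varepsilon},
\end{equation}
whenever $Q'$ runs over the cubes of side $1/K$ tiling $Q_0$ and
$\widehat{F_{Q'}}$ is supported within $O(K^{-2})$ of the graph of $q$ over $Q'$.

A linear change of variables, bounded together with its inverse in terms of $A$,
brings $q$ to the form $\pm(\xi_1^2+\dots+\xi_m^2)$, with an additional term
$\mu\xi_{n-1}^2$, $|\mu|\le C_A$, if $v=1$. In the latter case we first split the
sum into $O(K)$ Fourier slabs of width $1/K$ in $\xi_{n-1}$. Interpolation
between $L^2$ and $L^\infty$ shows that this costs a factor
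$CK^{1-2/p}=CK^{1/r}$. On each slab $\mu\xi_{n-1}^2$ is affine up to
$O(K^{-2})$, so after a shear we can apply \eqref{BD} with $x_{n-1}$ fixed, and
then Minkowski's inequality. If $v=0$ we apply \eqref{BD} directly. In both
cases we obtain \eqref{dec} with the Fourier projections to the cubes of side
$1/K$ in the new variables on the right. These projections are uniformly bounded
on $L^p$. Each of them involves $O(1)$ of the $F_{Q'}$, and each $F_{Q'}$ is
involved in $O(1)$ of them. This proves \eqref{dec}.

By the continuity of $\nabla^2\phi$ there is a negative power $\ell_0$ of $K$
such that $\phi_{Q,\ell^2}$ differs by at most $K^{-2}$ from the quadratic Taylor
form of $\phi$ at $\xi_Q$, whenever $Q$ has side $\ell\le\ell_0$. As $C_\phi$ is
non-decreasing, we may assume that $R=\delta^{-2}$ with $\delta=K^{-j}$ and
$K^2\delta\le\ell_0$. All cubes below are $K$-adic, and $\theta$ denotes those
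of side $\delta$. For $Q$ of side $\ell$ put
\[
U_Q(x)=\beta(x_n/R)u_Q(x),\qquad
|x|_Q=\ell|x'+x_n\nabla\phi(\xi_Q)|+\ell^2|x_n|,
\]
and, with $\rho_\theta(x)=\delta^{n+1}(1+|x|_\theta)^{-10n}$,
\[
G_Q=\sum_{\theta\subset Q}|U_\theta|^2*\rho_\theta,\qquad
I_Q=\int|U_Q|^pG_Q^{1-p/2}\,dx.
\]
We discard the cubes on which $g$ vanishes almost everywhere, so that $G_Q>0$.

The Fourier transform of $U_\theta$ is supported in a box tangent to the graph,
with sides $O(\delta)$ and thickness $O(\delta^2)$. Hence
$|U_\theta|^2\le CG_\theta$. Also
$\n{U_\theta}^2_{L^2}=CR\n{g}^2_{L^2(\theta)}$. For $Q$ of side $K\delta$ it
follows that $|U_Q|^2\le CK^{n-1}G_Q$, and so
\begin{equation}\label{bottom}
I_Q\le C_K\int G_Q\le C_KR\n{g}^2_{L^2(Q)}.
\end{equation}

Now let $Q$ have side $\ell$ with $K^2\delta\le\ell\le\ell_0$, and let $Q'$ run
over its subcubes of side $\ell/K$. For $\theta\subset Q$ we have
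$|x|_\theta\le C(\delta/\ell)|x|_Q\le CK^{-2}|x|_Q$. Thus $G=G_Q$ and each
$G=G_{Q'}$ satisfy
\begin{equation}\label{slow}
G(x)\le C(1+K^{-2}|x-y|_Q)^{10n}G(y)\qquad(x,y\in\Rn).
\end{equation}
Fix a non-zero Schwartz function $\psi$ with $\widehat\psi$ supported in the
unit ball, and put $\psi_y(x)=\psi(K^{-2}L_Q(x-y))$, where $L_Q$ is the map
\eqref{change} with $h=\ell^2$. After a modulation and the change of variables
$L_Q$, estimate \eqref{dec} applies to the functions $U_{Q'}\psi_y$. Since
$G_Q=\sum G_{Q'}$, H\"older's inequality then gives
\[
G_Q(y)^{1-p/2}\int|U_Q\psi_y|^p\,dx
\le D^{p/2}\sum_{Q'}G_{Q'}(y)^{1-p/2}\int|U_{Q'}\psi_y|^p\,dx.
\]
By \eqref{slow}, the integral $\int G(y)^{1-p/2}|\psi_y(x)|^p\,dy$ is comparable
to $G(x)^{1-p/2}\n{\psi_0}_{L^p}^p$, with constants independent of $K$.
Integration in $y$ therefore yields
\[
I_Q\le(CD)^{p/2}\sum_{Q'}I_{Q'}.
\]
We fix $K$ so large that $CD\le K^{v/r+2\varepsilon}$. Iterating at most $j$
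times and using \eqref{bottom}, we obtain for $Q$ of side $\ell_0$
\begin{equation}\label{refined}
I_Q^{2/p}\le CR^{\frac v{2r}+\frac2p+\varepsilon}\n{g}_{L^2(Q)}^{4/p}.
\end{equation}

Finally, let $\n{w}_\phi=1$. By \eqref{W} we have $W\le C$, and integration
along the lines with direction $(-\nabla\phi(\xi_\theta),1)$ gives
$\rho_\theta*W\le C/R$. Hence $\int G_QW^r\le C\n{g}^2_{L^2(Q)}$. By \eqref{W},
H\"older's inequality and \eqref{refined},
\[
\int|u_Q|^2w\le C\int|U_Q|^2W
\le CI_Q^{2/p}\Big(\int G_QW^r\Big)^{1/r}
\le CR^{\frac{v+m}{m+2}+\varepsilon}\n{g}^2_{L^2(Q)}.
\]
Here $v+m=n-1$ and $m+2=n+1-v$. It remains to sum over the cubes of side
$\ell_0$, whose number does not depend on $R$.
\end{proof}

In the remaining proofs we use the following remark. Write a $C^2$ hypersurface
near one of its points as a graph over the tangent plane. Using a cut-off at a
small scale, we may replace the graph function near that point by its quadratic
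Taylor polynomial. The change tends to zero in $C^2$ with the scale, and a
smooth hypersurface stays smooth.

\begin{proof}[Proof of Theorem \ref{Th:curved}]
The paraboloid $\xi_n=\xi_1^2+\dots+\xi_{n-1}^2$ contains the points
$(a/N,|a|^2/N^2)$, $a\in\Z^{n-1}$. So Theorem \ref{Th:lattice} applies to any
hypersurface containing an open piece of it, with
\[
t_1=\dots=t_{n-1}=t=1,\qquad t_n=2,\qquad\kappa=n-1.
\]
Here $\tau=\max\{n+1,s+1\}$, and the modified exponent is $\max\{n+1,s\}$. This
proves \eqref{curved}. Applying the above remark to a sphere of radius $1/2$, we
obtain a smooth closed hypersurface with definite second fundamental form which
contains an open piece of the paraboloid, and we perturb it with $s=n$. Small
$C^2$ perturbations keep the second fundamental form definite, so all the
asserted equalities follow from Theorem \ref{Th:upper} with $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:general}]
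Take a smooth closed hypersurface containing an open piece of the hyperplane
$\xi_n=0$. Theorem \ref{Th:lattice} applies with $t_1=\dots=t_{n-1}=t=1$,
$t_n=0$ and $\kappa=n-1$. Since $\tau=\max\{n-1,s\}$, this gives the lower bound
for all $s\ge1$.

We turn to \eqref{general}. If $s\le n-1$ it follows from \eqref{AH}. If
$1<s\le2$, divide $Q_0$ into $O(R^{(n-1)/s})$ cubes of side $\ell$ comparable to
$R^{-1/s}$. The gradients of the functions $\phi_{Q,\ell^s}$ are uniformly
bounded, so \eqref{subadd} and \eqref{AH} give $C_\phi(R)\le CR^{(n-1)/s}$.

There remains the case $2<s\le3$ and $n\in\{2,3\}$. Let $R\ge1$. Subdivide $Q_0$
dyadically, and stop at a cube $Q$ of side $\ell$ as soon as
\[
\ell^sR\le1\qquad\text{or}\qquad\min_Q\n{\nabla^2\phi}\ge\ell^{s-2},
\]
where the norm is the operator norm. If we stop at $Q\ne Q_0$, both conditions
fail for its parent. As $\nabla^2\phi$ is H\"older continuous of order $s-2$,
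every stopping cube thus satisfies $\ell^sR\ge2^{-s}$ and
$\max_Q\n{\nabla^2\phi}\le C\ell^{s-2}$. In particular the functions
$\phi_{Q,\ell^s}$ are uniformly bounded in $C^s$.

If the first stopping condition holds, we use \eqref{AH}. If the second holds,
the Hessian of $\phi_{Q,\ell^s}$ has at each point an eigenvalue of modulus at
least $1$. Then Theorem \ref{Th:upper} applies with $m=1$ and $v=n-2$, and its
exponent is $(n-1)/3\le(n-1)/s$. In both cases
\[
C_{\phi_{Q,\ell^s}}(\ell^sR)\le C(\ell^sR)^{\frac{n-1}s+\varepsilon}
\le CR^{\frac{n-1}s+\varepsilon}|Q|.
\]
Summing by \eqref{subadd}, we obtain \eqref{general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:generic}]
If $v(\Sigma)=2$, then \eqref{generic} follows from \eqref{AH}. If $n=2$ and
$v(\Sigma)=1$, it is the case $s=2$ of Theorem \ref{Th:general}. In the other
cases it follows from Theorem \ref{Th:upper}, whose hypothesis holds for some
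$A$ by compactness.

The $C^2$ embeddings of a closed manifold form an open subset of a Banach space.
On this set $v(\Sigma)$ is upper semicontinuous and takes finitely many values,
so it is locally constant on an open dense subset. For fixed $R$, the constant
$C_\Sigma(R)$ is lower semicontinuous, because by \eqref{ext} it is a supremum
of continuous functions of the embedding. Consequently
\[
\{\alpha(\Sigma)\ge a\}
=\bigcap_{q\ge1}\ \bigcup_{R>q}\ \{C_\Sigma(R)>R^{a-1/q}\}
\]
is a $G_\delta$ set for each $a$. It is therefore enough to approximate in $C^2$
a given closed $\Sigma$ with $v(\Sigma)=v$ by hypersurfaces with
$\alpha\ge(n-1)/(n+1-v)$. In each case we choose a point of $\Sigma$, make
$\Sigma$ a quadric near it by the remark above, and normalise the quadric by an
affine map.

If $v=0$, the quadric is the paraboloid, and we argue as in the proof of Theorem
\ref{Th:curved} with $s=2$.

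If $v=2$, we choose a point with $v(\xi)\ge2$. The quadric then contains an open
piece of the plane $\xi_3=\dots=\xi_n=0$. Theorem \ref{Th:lattice} applies with
$s=2$, $t_1=t_2=t=1$ and the other $t_i$ equal to zero, and $\kappa=\tau=2$.

Let $v=1$. The set of points where the second fundamental form is definite is
open. It is not empty, since it contains a point farthest from the origin, and
it is not all of $\Sigma$. As $\Sigma$ is connected, this set has a boundary
point. There the form is semidefinite and degenerate, and its rank is $n-2$
because $v=1$. So we may take the quadric to be the cylinder
\[
\xi_n=\xi_1^2+\dots+\xi_{n-2}^2.
\]
It contains the points $(a/N,\,b/N^n,\,|a|^2/N^2)$ with $a\in\Z^{n-2}$ and
$b\in\Z$. Theorem \ref{Th:lattice} applies with $s=2$ and
\[
t_1=\dots=t_{n-2}=1,\qquad t_{n-1}=t=n,\qquad t_n=2,\qquad\kappa=2n-2.
\]
Both expressions in \eqref{tau} equal $2n$, so that $\kappa/\tau=(n-1)/n$, as
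required.
\end{proof}

\end{document}
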